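\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{conjecture}{Genus Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb C)}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb C)}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PML}{\mathrm{PML}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\title[Counterexamples to the genus conjecture]{Counterexamples to the genus conjecture\\ of Dunfield, Friedl and Jackson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
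Dunfield, Friedl and Jackson conjectured that the twisted Alexander polynomial of the holonomy representation of a hyperbolic knot of genus $g$ in $S^3$ has degree $4g-2$. We disprove this in every genus $g\ge 6$, with a deficit that grows linearly in $g$. The examples can be chosen so that the degree is too small along the whole canonical component of the character variety, or so that they have no symmetries. No fixed higher-dimensional representation of $\SL$ repairs the conjecture. For hyperbolic knots in $\Z/2$-homology spheres we give explicit examples with degree at most $2$ and arbitrarily large Thurston norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset S^3$ be a nontrivial knot of genus $g$ with exterior $X$, and let $\alpha\colon\pi_1X\to\GL_d(\C)$ be a representation. If the twisted Alexander polynomial (twisted torsion) $\tau(K,\alpha)\in\C(t)$ is nonzero, then
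\begin{equation}\label{eq:FK}
\deg\tau(K,\alpha)\le d\,(2g-1)
\end{equation}
by Friedl and Kim \cite{FK}. Friedl, Kim and Kitayama \cite{FKK} showed that the two sides have the same parity when $\alpha$ is self-dual, and that $\tau(K,\alpha)$ is a symmetric Laurent polynomial when $\alpha$ is an irreducible representation into $\SL$. Friedl and Vidussi \cite{FV} proved that \eqref{eq:FK} is an equality for some $\alpha$, but their proof gives no canonical $\alpha$.

A hyperbolic knot does have a canonical representation, namely a lift $\rho\colon\pi_1X\to\SL$ of its holonomy. Using \cite{FKK}, Dunfield, Friedl and Jackson \cite{DFJ} defined the \emph{hyperbolic torsion polynomial} $\T_K$ as the symmetric normalization of $\tau(K,\rho)$. It is never zero \cite[Theorem 1.1]{DFJ}, and its degree does not depend on the lift. The following is the first half of \cite[Conjecture 1.4]{DFJ}, in the precise form of \cite[Conjecture 1.1]{AD}.

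\begin{conjecture}
Every hyperbolic knot $K\subset S^3$ of genus $g$ satisfies $\deg\T_K=4g-2$.
\end{conjecture}

\subsection*{Previous results}
The conjecture was checked numerically in \cite{DFJ} for all $313{,}209$ hyperbolic knots with at most $15$ crossings. Morifuji \cite{Mo} and Morifuji and Tran \cite{MT} proved it for families of $2$-bridge knots. Agol and Dunfield \cite{AD} proved it for all libroid knots, a class that contains all fibered knots and all special arborescent knots. The analogous statement for the $3$-dimensional adjoint representation was already known to fail \cite{DFJ}.

Two variants have been proposed. The weaker \cite[Conjecture 1.7]{DFJ} predicts degree $4g-2$ at a generic point of the \emph{canonical component} $X_0$ of the $\SL$-character variety, the component containing the character of $\rho$. In a more general setting, Dunfield, Garoufalidis and Yoon \cite{DGY} asked whether, for every cusped hyperbolic $3$-manifold with $b_1=1$, some lift of the holonomy gives a polynomial whose degree is twice the Thurston norm. They confirmed this for $59{,}068$ census manifolds; see also \cite{Li}.

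\subsection*{New results}
We show that the conjecture and both variants are false.

\begin{mainthm}\label{A}
For every $g\ge 6$ there is a hyperbolic knot $K\subset S^3$ of genus $g$ with
\[
\deg\T_K\le 4g-2-4\lfloor g/6\rfloor .
\]
Moreover, $K$ can be chosen to have either one of the following properties.
\begin{enumerate}
\item[(i)] $K$ has period $3$, and the torsion polynomial of every character in $X_0$ is zero or satisfies the same bound.
\item[(ii)] The isometry group of $S^3\setminus K$ is trivial.
\end{enumerate}
\end{mainthm}

Part (i) follows from the case $p=3$ of a more general statement.

\begin{mainthm}\label{B}
Let $p$ be an odd prime and let $k,m\ge1$. There is a hyperbolic knot $K\subset S^3$ of genus $g=\frac12(p-1)(2pk+m-1)$, invariant under a rotation $\sigma$ of order $p$, with the following property. Let $\alpha\colon\pi_1X\to\GL_d(\C)$ be any representation such that $\alpha\circ\sigma_*$ is conjugate to $\alpha$ and $\tau(K,\alpha)\neq0$. Then
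\[
\deg\tau(K,\alpha)\le d\,(2g-1)-2k\,r(p-r),
\]
where $r\in\{0,\dots,p-1\}$ is the residue of $d$ modulo $p$. The conjugacy hypothesis holds for $\alpha=R\circ\rho$, for every representation $R\colon\SL\to\GL_d(\C)$.
\end{mainthm}

Thus, for any $d_0$ and $k$, there is a single hyperbolic knot whose genus is underestimated by at least $k$ by all the representations $R\circ\rho$ of dimension at most $d_0$: take $p>d_0$.

The polynomial $\T_K$ is defined in \cite{DFJ} for hyperbolic knots in any $\Z/2$-homology sphere. In that generality its degree gives no upper bound on the Thurston norm at all.

\begin{mainthm}\label{C}
For every prime $p\ge5$ there is an explicit hyperbolic knot exterior $N$ in a $\Z/2$-homology sphere such that a generator of $H^1(N;\Z)\cong\Z$ has Thurston norm $p-2$, while the torsion polynomials of both lifts of the holonomy have degree at most $2$.
\end{mainthm}

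We do not settle the second half of \cite[Conjecture 1.4]{DFJ}, which says that $\T_K$ is monic only for fibered knots. Our knots in $S^3$ depend on a large power of a pseudo-Anosov map, and we do not estimate their crossing numbers.

\subsection*{The idea}
Suppose that $K$ has period $3$ and that $S$ is an invariant Seifert surface of minimal genus. The rotation acts on the flat $\C^2$-bundle $E$ of $\rho$, with trace $-1$ at each point of the axis. Its Lefschetz number on $H_*(S;E)$ is therefore $-n$, where $n$ is the \emph{geometric} intersection number of $S$ with the axis. If $\deg\T_K=4g-2$, then $H_*(S;E)$ is the twisted homology of the infinite cyclic cover, so $n$ cannot depend on $S$. We construct a hyperbolic knot of genus $6$ with two such surfaces, one with $n=1$ and one with $n=7$.

Splitting the Alexander module of a periodic knot into eigenspaces goes back to Murasugi \cite{Mu}. Naik \cite{Na} compared the result with invariant Seifert surfaces, and Hillman, Livingston and Naik \cite{HLN} gave a twisted version. To control genus and hyperbolicity we use distance in the curve graph, following Kobayashi \cite{Ko}, Hempel \cite{He} and Scharlemann \cite{Sc}.

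\section{An equivariant bound for the degree}

Let $N$ be a compact connected oriented $3$-manifold whose boundary is a torus. Let $\phi\in H^1(N;\Z)$ be primitive, with infinite cyclic cover $N_\infty$, and let $E$ be a flat complex vector bundle of rank $d$ on $N$. In this section all homology has coefficients in $E$ or its pullback. The torsion $\tau=\tau(N,\phi,E)$ is nonzero exactly when $H_*(N_\infty)$ is finite-dimensional. In that case it is, up to a unit, the quotient of the orders of the $\C[t^{\pm1}]$-modules $H_1(N_\infty)$ and $H_0(N_\infty)$; see \cite{KL,FKK}. Hence
\begin{equation}\label{eq:deg}
\deg\tau=\dim H_1(N_\infty)-\dim H_0(N_\infty).
\end{equation}

Let $S_1,\dots,S_q$, $q\ge2$, be disjoint connected properly embedded surfaces with nonempty boundary, each dual to $\phi$. Assume that they cut $N$ into pieces $M_1,\dots,M_q$, where $M_j$ runs from $S_j$ to $S_{j+1}$ (indices modulo $q$). Put $M=M_1\cup\dots\cup M_{q-1}$. If $\sigma$ acts on a vector space $V$, we write $V^\zeta$ for its $\zeta$-eigenspace.

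\begin{proposition}\label{prop:bound}
Let $\sigma$ be a diffeomorphism of $M$ of odd prime order $p$ that preserves each $S_j$. Suppose that the action of $\langle\sigma\rangle$ lifts to an action on the flat bundle $E|_M$. Let $P_j$ be the finite set of fixed points of $\sigma$ in $S_j$, and for $\zeta^p=1$ put
\[
e_j(\zeta)=\frac dp\bigl(|P_j|-\chi(S_j)\bigr)-\sum_{x\in P_j}\dim E_x^\zeta .
\]
If $\tau\ne0$, then
\[
\deg\tau\le\sum_{\zeta^p=1}\ \min_j e_j(\zeta).
\]
\end{proposition}

\begin{proof}
Lift $M$ homeomorphically to $N_\infty$, so that $N_\infty=N_-\cup_{S_1}M\cup_{S_q}N_+$. Each $S_j$ divides $N_\infty$ into two connected halves $Y_\pm$. The finite-dimensional space $H_1(N_\infty)$ is carried by a compact set, and a deck transformation moves this set into either half. So both maps $H_1(Y_\pm)\to H_1(N_\infty)$ are onto. In particular this holds for $N_\pm$.

\emph{Degree one.} Let $L\subset\bigoplus_jH_1(S_j)$ consist of the tuples $(y_1,\dots,y_q)$ such that $y_j$ and $y_{j+1}$ have the same image in $H_1(M_j)$ for all $j<q$. All entries of such a tuple have the same image in $H_1(N_\infty)$, and this defines a linear map $\Phi\colon L\to H_1(N_\infty)$.

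The map $\Phi$ is onto. Indeed, given $z\in H_1(N_\infty)$, choose preimages $z_\pm\in H_1(N_\pm)$. In the Mayer--Vietoris sequence
\[
\bigoplus_{j=1}^qH_1(S_j)\longrightarrow H_1(N_-)\oplus\bigoplus_{j=1}^{q-1}H_1(M_j)\oplus H_1(N_+)\longrightarrow H_1(N_\infty)
\]
the element $(z_-,0,\dots,0,-z_+)$ maps to zero. Any preimage of it lies in $L$ and is sent to $z$ by $\Phi$.

The subspace $L$ is $\sigma$-invariant, so $L=\bigoplus_\zeta L^\zeta$. For every $j$, the restriction of $\Phi$ to $L^\zeta$ factors through $H_1(S_j)^\zeta$. Therefore
\begin{equation}\label{eq:H1}
\dim H_1(N_\infty)\le\sum_\zeta\min_j\dim H_1(S_j)^\zeta .
\end{equation}

\emph{Degree zero.} Fix $j$. The translates of $Y_+$ that contain $Y_+$ exhaust $N_\infty$. The inclusion of $Y_+$ into such a translate induces on $H_0$ a surjection between spaces of the same finite dimension. Hence $H_0(Y_+)\cong H_0(N_\infty)$, and likewise for $Y_-$. Since $H_1(Y_+)\to H_1(N_\infty)$ is onto, the sequence
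\[
0\to H_0(S_j)\to H_0(Y_-)\oplus H_0(Y_+)\to H_0(N_\infty)\to0
\]
is exact, so $\dim H_0(S_j)=\dim H_0(N_\infty)$. The surjections $H_0(S_j)\to H_0(M)\to H_0(N_\infty)$ are thus isomorphisms, and the first is equivariant. It follows that the numbers $\dim H_0(S_j)^\zeta$ do not depend on $j$ and sum over $\zeta$ to $\dim H_0(N_\infty)$. With \eqref{eq:deg} and \eqref{eq:H1} this gives
\[
\deg\tau\le\sum_\zeta\min_j\bigl(\dim H_1(S_j)^\zeta-\dim H_0(S_j)^\zeta\bigr).
\]

\emph{Counting cells.} Choose an invariant cell structure on $S_j$ in which the points of $P_j$ are vertices and all other cells are permuted freely. A free orbit of cells contributes dimension $d$ to each eigenspace of the twisted chain complex, and a fixed vertex $x$ contributes $E_x^\zeta$. So the $\zeta$-eigencomplex has Euler characteristic $-e_j(\zeta)$. As $H_2(S_j)=0$, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:two}
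In Proposition \ref{prop:bound}, suppose that $q=2$, that $\chi(S_1)=\chi(S_2)=1-2g$, and that $|P_2|-|P_1|=2pk$ with $k\geq 1$. Suppose also that $d_\zeta=\dim E_x^\zeta$ is independent of $x\in P_1\cup P_2$. If $\tau\neq 0$, then
\[
\deg\tau\le d\,(2g-1)-2k\,r(p-r),
\]
where $r\in\{0,\dots,p-1\}$ is the residue of $d$ modulo $p$.
\end{corollary}

\begin{proof}
Put $a_\zeta=p\,d_\zeta-d$. Then $\sum_\zeta a_\zeta=0$, $\sum_\zeta e_1(\zeta)=d(2g-1)$, and $e_2(\zeta)=e_1(\zeta)-2ka_\zeta$. Hence $\deg\tau\le d(2g-1)-2ka$, where $a$ is the sum of the positive $a_\zeta$. It remains to show that $a\ge r(p-r)$, and we may assume $r\neq0$.

Since $a_\zeta\equiv-r\pmod p$, each $a_\zeta$ is either at least $p-r$ or at most $-r$. If at least $r$ of them are positive, we are done. Otherwise more than $p-r$ of them are negative, and we are again done because the negative ones sum to $-a$.
\end{proof}

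\begin{lemma}\label{lem:lift}
Let $\sigma$ be a diffeomorphism of $N$ of order $p$ with $\sigma^*E\cong E$ as flat bundles. Then the action of $\langle\sigma\rangle$ lifts to $E$.
\end{lemma}

\begin{proof}
Let $s$ be a flat automorphism of $E$ covering $\sigma$. Then $u=s^p$ is an invertible element of the finite-dimensional algebra of flat endomorphisms of $E$. So $u$ has a $p$-th root $v$ that is a polynomial in $u$. This root commutes with $s$, and $(sv^{-1})^p=1$.
\end{proof}

\section{Knots that are far from all meridians}

Let $\Sigma\subset S^3$ be a closed connected surface of genus $2g\geq2$. It divides $S^3$ into two irreducible manifolds $H_+$ and $H_-$. A \emph{meridian} of $H_\pm$ is an essential simple closed curve on $\Sigma$ that bounds a disk in $H_\pm$. Let $\D_\pm$ be the set of meridians of $H_\pm$, and put $\D=\D_+\cup\D_-$. We write $\dist$ for distance in the curve graph of $\Sigma$. We use the following case of a result of Scharlemann.

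\begin{lemma}[{\cite[Proposition 2.5]{Sc}}]\label{lem:Sch}
Let $H$ be a compact orientable irreducible $3$-manifold with connected compressible boundary. Let $Q\subset H$ be a connected orientable properly embedded incompressible surface with $\partial Q\neq\emptyset$ that is neither a disk nor boundary-parallel. Then every component of $\partial Q$ is within distance $1-\chi(Q)$ of a meridian of $H$.
\end{lemma}

\begin{proposition}\label{prop:far}
Suppose that $\D_+$ and $\D_-$ are nonempty and that neither $H_+$ nor $H_-$ contains an incompressible torus. Let $K\subset\Sigma$ be a curve that divides $\Sigma$ into two surfaces $S_1,S_2$ of genus $g$, and suppose that $\dist(K,\D)>2g+1$. Let $X$ be the exterior of $K$.
\begin{enumerate}
\item[(a)] The surfaces $S_1$ and $S_2$ are incompressible and not parallel in $X$.
\item[(b)] Every incompressible Seifert surface of genus at most $g$ is isotopic to $S_1$ or $S_2$. In particular, $K$ has genus $g$.
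\item[(c)] Every incompressible torus in $X$ is boundary-parallel.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $S=S_1\sqcup S_2$ as properly embedded in $X$. It cuts $X$ into copies of $H_+$ and $H_-$, with $\partial H_\pm=S_1\cup A_\pm\cup S_2$. Here $A_\pm\subset\partial X$ is an annulus whose core corresponds to $K$.

No meridian is disjoint from $K$, so $S$ is incompressible, and in particular $K$ is knotted. If $S_1$ and $S_2$ were parallel, one of $H_\pm$ would be a product $S_1\times I$ with $A_\pm=\partial S_1\times I$. For a nonseparating arc $a\subset S_1$, the meridian $\partial(a\times I)$ misses an essential closed curve of $S_1$. This would give $\dist(K,\D)\le2$, so (a) holds.

Let $T$ be either an incompressible Seifert surface of genus at most $g$ or an incompressible torus. Isotope $T$ so that it is transverse to $S$, with $\partial T\cap\partial S=\emptyset$, and so that $T\cap S$ has as few components as possible. By the usual innermost disk arguments, every curve of $T\cap S$ is essential in both surfaces, and every piece $Q$ of $T$ cut along $S$ is incompressible in $H_\pm$. No piece is a disk, so $\chi(Q)\ge1-2g$. No piece is closed, since $H_\pm$ contains no incompressible torus. Each component of $\partial Q$ is within distance $1$ of $K$. If $Q$ were not boundary-parallel, Lemma \ref{lem:Sch} would give $\dist(K,\D)\le 2g+1$. So every piece $Q$ is parallel to a subsurface $Q'\subset\partial H_\pm$.

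Suppose that $T$ is a Seifert surface, and let $Q$ be the piece containing $\partial T$. The curve $\partial T$ is a core of $A_\pm$ and separates $\partial H_\pm$. So $Q'$ lies in the union of one $S_i$ and the adjacent half of $A_\pm$. If $Q$ had another boundary component, we could reduce $T\cap S$ by pushing the product region between $Q$ and $Q'$ across $S_i$, sliding $\partial T$ across $\partial S_i$. Hence $Q=T$, and $T$ is parallel to $S_i$. This proves (b).

Suppose that $T$ is a torus. Then all pieces are annuli. By minimality no $Q'$ lies in $S$, so each $Q'$ is the union of $A_\pm$ with collars of $\partial S_1$ and $\partial S_2$. Thus $T$ is homotopic into $\partial X$, and so it is boundary-parallel \cite{Wa}.
\end{proof}

\section{Invariant curves that are far from all meridians}\label{sec:curves}

Let $\sigma$ be a rotation of $S^3$ of odd prime order $p$. The quotient is again a $3$-sphere, and the axis maps to an unknot $A$. Fix $b,h\ge2$. Let $F$ be the surface obtained from a $b$-bridge sphere for $A$ by adding $h$ trivial handles away from $A$. It bounds two handlebodies $V_\pm$ of genus $h$, each meeting $A$ in $b$ trivial arcs. Let $\Sigma$ and $H_\pm$ be the preimages of $F$ and $V_\pm$.

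Choose disjoint disks in $V_\pm\setminus A$ that cut $V_\pm$ into balls of two kinds:
\begin{itemize}
\item $b$ balls that each contain one unknotted arc of $A$ and meet $F$ in a disk;
\item balls that miss $A$ and meet $F$ in a pair of pants.
\end{itemize}
The preimage $\mathcal E_\pm$ of this disk system cuts $H_\pm$ into balls, so $H_\pm$ is a handlebody. As before, $\D_\pm$ denotes its set of meridians and $\D=\D_+\cup\D_-$.

Put $F^\circ=F\setminus A$. Curves on $F^\circ$ are assumed to be essential and not peripheral. For a multicurve or measured lamination $c$ on $F^\circ$, write $\tilde c$ for its full preimage in $\Sigma$. This defines a continuous map $\PML(F^\circ)\to\PML(\Sigma)$ of spaces of projective measured laminations.

\begin{proposition}\label{prop:exist}
Let $J$ be a curve on $F^\circ$ with connected preimage, and let $n_0\geq 0$. There is a diffeomorphism $\tilde f$ of $\Sigma$ that commutes with $\sigma$ and satisfies $\dist(\tilde f(\tilde J),\D)>n_0$.
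\end{proposition}

We use the following standard facts from Thurston's theory of surfaces; see \cite{FLP}. The intersection number $i(\cdot,\cdot)$ is continuous. The attracting laminations of pseudo-Anosov maps are dense in $\PML$. If $\lambda$ is the attracting lamination of $f$, then $f^n(c)\to\lambda$ for every curve $c$, and $i(\lambda,\nu)=0$ forces $\nu=\lambda$ in $\PML$. Finally, if $t_\delta$ is the Dehn twist about $\delta$ and $i(c,\delta)>0$, then $t_\delta^n(c)\to\delta$.

The next two lemmas give an equivariant form of the fact that the limit set of a handlebody is nowhere dense \cite{Ma}. The first is a version of Whitehead's wave argument. A multicurve on the boundary of a handlebody is \emph{disk-busting} if no meridian can be isotoped off it.

\begin{lemma}\label{lem:wave}
If $\gamma\subset\Sigma$ is disk-busting for $H_\pm$, then no measured lamination with support $\gamma$ lies in the closure $\overline{\D}_\pm\subset\PML(\Sigma)$.
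\end{lemma}

\begin{proof}
A \emph{cut system} is a set of disjoint meridians whose disks cut $H_\pm$ into a single ball. Choose a cut system $\mathcal M$ that meets $\gamma$ as few times as possible. Realize all curves as geodesics in a hyperbolic metric, and let $P$ be the planar surface obtained by cutting $\Sigma$ along $\mathcal M$. Every essential curve missing $\mathcal M$ is a meridian. Since $\gamma$ is disk-busting, every component of $\mathcal M$ crosses $\gamma$, every component of $\gamma$ crosses $\mathcal M$, and all components of $\Sigma\setminus(\mathcal M\cup\gamma)$ are disks.

A \emph{wave} is an essential arc in $P$ with both ends on the same boundary circle. We claim that no wave is disjoint from $\gamma$. Otherwise, surgery along the wave splits a curve $\mu\in\mathcal M$ into two meridians $\mu',\mu''\subset P$ with
\[
|\mu'\cap\gamma|+|\mu''\cap\gamma|=|\mu\cap\gamma|.
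\]
Both terms on the left are positive. One of $\mu',\mu''$ separates the two copies of $\mu$ in $P$. Replacing $\mu$ by it gives a cut system with fewer intersections with $\gamma$, which proves the claim. No wave is contained in $\gamma$ either, since a parallel copy would miss $\gamma$.

Suppose that meridians $\delta_n$ converge to a measured lamination with support $\gamma$. After passing to a subsequence, they converge in the Hausdorff topology to a geodesic lamination $\Lambda\supset\gamma$. For large $n$ the curve $\delta_n$ crosses $\mathcal M$, so an outermost arc in the disk it bounds yields a wave $\omega_n\subset\delta_n$. Every leaf of $\Lambda$ lies in $\gamma$ or misses $\gamma$. By the first paragraph, every leaf therefore crosses $\mathcal M$, and so the lengths of the $\omega_n$ are bounded. A subsequence of the $\omega_n$ then converges to a wave contained in a leaf of $\Lambda$. This wave lies in $\gamma$ or misses $\gamma$, a contradiction.
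\end{proof}

\begin{lemma}\label{lem:dense}
Each of the sets $\mathcal O_\pm=\{\lambda\in\PML(F^\circ):\tilde\lambda\notin\overline{\D}_\pm\}$ is open and dense.
\end{lemma}

\begin{proof}
Openness follows from continuity. We prove density for $\mathcal O_+$; the other case is identical. Call a multicurve $c$ on $F^\circ$ \emph{good} if $\tilde c$ is disk-busting for $H_+$. By Lemma \ref{lem:wave}, it is enough to show that good multicurves are dense.

\emph{A good multicurve exists.} The disks chosen in $V_+$ cut $F^\circ$ into pairs of pants and twice-punctured disks. Let $c_0$ be a multicurve that meets the boundary of each chosen disk twice, as follows. In each pair of pants it has one arc joining each two boundary circles. In each twice-punctured disk it has one arc, separating the punctures.

The curves $\partial\mathcal E_+$ cut $\Sigma$ into spheres with $3$ or $p$ holes. In each of these, the arcs of $\tilde c_0$ join the holes in a single cycle. They therefore cut the holed sphere into two disks, each of which meets each boundary circle in one arc.

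Suppose that some meridian misses $\tilde c_0$, and choose such a meridian meeting $\partial\mathcal E_+$ minimally. It does meet $\partial\mathcal E_+$, since otherwise it would lie in a disk of $\Sigma$. An outermost arc argument gives a subarc that is properly embedded in one holed sphere and has both ends on the same boundary circle. This subarc lies in one of the two disks just described. It can thus be pushed across that circle without meeting $\tilde c_0$, contradicting minimality. So $c_0$ is good.

\emph{Good multicurves are dense.} Let $\mathcal U\subset\PML(F^\circ)$ be open and nonempty. Choose the attracting lamination $\lambda\in\mathcal U$ of a pseudo-Anosov map, and curves $c_n\in\mathcal U$ $(n\geq 1)$ converging to $\lambda$. We may assume that no $c_n$ is good.

By the equivariant loop theorem \cite{MY}, the surface $\Sigma\setminus\tilde c_n$ has a compressing disk in $H_+$ whose translates under $\langle\sigma\rangle$ are pairwise equal or disjoint. The boundary of this disk misses the axis, because a rotation of order $p\ge3$ preserves no embedded curve through its center. So the boundary projects to a curve $\delta_n$ on $F^\circ$ that misses $c_n$, and all components of $\tilde\delta_n$ are meridians of $H_+$. Every accumulation point $\nu$ of the $\delta_n$ satisfies $i(\lambda,\nu)=0$. Hence $\delta_n\to\lambda$, and some $\delta=\delta_n$ lies in $\mathcal U$.

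The map $t_\delta^p$ lifts to a product of powers of Dehn twists about the meridians $\tilde\delta$, and this product extends over $H_+$. So all the multicurves $t_\delta^{pn}(c_0)$ are good. Since $c_0$ is good, $i(c_0,\delta)>0$. These multicurves therefore converge to $\delta$, and eventually lie in $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
By Lemma \ref{lem:dense}, there is a pseudo-Anosov map $f$ of $F^\circ$ whose attracting lamination $\lambda$ lies in $\mathcal O_+\cap\mathcal O_-$. After passing to a power, $f$ fixes each puncture and acts trivially on $H_1(F^\circ;\Z/p)$. It then lifts to a map $\tilde f$ of $\Sigma$ commuting with $\sigma$. The mapping class of $\tilde f$ is pseudo-Anosov, with attracting lamination $\tilde\lambda\notin\overline{\D}$.

We finish with the argument of \cite{Ko,He}. Suppose that $\dist(\tilde f^n(\tilde J),\D)\le n_0$ for all $n$. Choose curves
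\[
\tilde f^n(\tilde J)=\gamma_n^0,\ \gamma_n^1,\ \dots,\ \gamma_n^{n_0}\in\D
\qquad\text{with}\qquad i(\gamma_n^j,\gamma_n^{j+1})=0.
\]
Along a subsequence, each $\gamma_n^j$ converges to some $\nu_j\in\PML(\Sigma)$. Then $\nu_0=\tilde\lambda$ and $i(\nu_j,\nu_{j+1})=0$, so by induction $\nu_j=\tilde\lambda$ for all $j$. But $\nu_{n_0}\in\overline{\D}$, a contradiction. So some power of $\tilde f$ has the required property.
\end{proof}

\section{The periodic counterexamples}\label{sec:periodic}

\begin{proof}[Proof of Theorem \ref{B}]
\emph{The knot.} Apply Section \ref{sec:curves} with
\[
h=(p-1)k,\qquad b=m+pk .
\]
The surface $F$ meets $A$ in $b$ positive and $b$ negative points. Select $m$ of these points so that their signs sum to $1$ if $m$ is odd and to $2$ if $m$ is even. Let $F_2\subset F$ be a disk containing exactly the other $m+2pk$ points. Let $F_1$ be the complementary surface of genus $h$, and let $J$ be their common boundary.

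The linking number of $J$ and $A$ is $\pm1$ or $\pm2$, so it is prime to $p$. Hence $\tilde J$ is connected, and so are the preimages $S_1,S_2$ of $F_1,F_2$. By the Riemann--Hurwitz formula,
\[
\chi(S_1)=p(1-2h)-(p-1)m,\qquad \chi(S_2)=p-(p-1)(m+2pk).
\]
Both numbers equal $1-2g$, where $g=\frac12(p-1)(2pk+m-1)$.

Take $\tilde f$ as in Proposition \ref{prop:exist} with $n_0=2g+1$. Put $K=\tilde f(\tilde J)$, and replace each $S_i$ by $\tilde f(S_i)$. Then $S_1$ and $S_2$ are $\sigma$-invariant Seifert surfaces of genus $g$ for $K$. They contain $m$ and $m+2pk$ fixed points of $\sigma$, respectively. By Proposition \ref{prop:far}, $K$ has genus $g$ and is not a satellite knot.

\emph{The bound.} Take the exterior $X$ to be $\sigma$-invariant and to contain the axis. Let $E$ be the flat bundle of a representation $\alpha$ as in the theorem. By Lemma \ref{lem:lift}, the action of $\langle\sigma\rangle$ lifts to $E$. The axis is connected, so $\dim E_x^\zeta$ is the same at all fixed points $x$. Corollary \ref{cor:two}, with $M=H_+\cap X$, gives
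\[
\deg\tau(K,\alpha)\le d\,(2g-1)-2k\,r(p-r).
\]

\emph{Hyperbolicity.} For the trivial one-dimensional representation we have $\tau=\Delta_K/(t-1)$, where $\Delta_K$ is the Alexander polynomial. So the bound gives $\deg\Delta_K<2g$, and $K$ is not a torus knot. By Thurston's hyperbolization theorem, $K$ is hyperbolic.

\emph{The holonomy.} Since $\sigma$ preserves orientation, Mostow rigidity shows that $\rho\circ\sigma_*$ is conjugate to a lift of the holonomy. There are two lifts, distinguished by whether a meridian of $K$ has trace $2$ or $-2$. As $\sigma$ preserves the free homotopy class of this meridian, $\rho\circ\sigma_*$ is conjugate to $\rho$ in $\SL$. The same then holds for $R\circ\rho$ in $\GL_d(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}, with property (i)]
Apply Theorem \ref{B} with $p=3$, $k=\lfloor g/6\rfloor$ and $m=g-6k+1$. The resulting knot has genus $6k+m-1=g$. With $d=r=2$ we obtain $\deg\T_K\le4g-2-4k$.

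Near the character of $\rho$, the character variety is a smooth curve on which the trace of a meridian of $K$ is a local coordinate; see \cite[Appendix B]{BP}. The regular map $\sigma^*$ fixes this character and preserves this trace. So $\sigma^*$ is the identity near this character, and hence on the irreducible curve $X_0$.

An irreducible representation is determined up to conjugacy by its character. Theorem \ref{B} therefore gives the same bound at every irreducible character in $X_0$ whose polynomial is nonzero. The irreducible characters are dense in $X_0$, and the coefficients of the symmetrized torsion polynomial are regular functions on $X_0$ \cite[Theorem 1.5]{DFJ}. So the coefficient of $t^j$ vanishes on all of $X_0$ whenever $|j|>2g-1-2k$.
\end{proof}

\section{Counterexamples without symmetry}

Proposition \ref{prop:bound} needs a symmetry only on the region between the two surfaces. We now destroy the global symmetry by a mutation on the other side. This section uses two further results.
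\begin{itemize}
\item (Kawauchi \cite{Ka}, applied to the trivial two-string tangle.) There is a two-string tangle in a ball whose exterior $Z$ is hyperbolic with totally geodesic boundary and has trivial isometry group.
\item (Ruberman \cite[Theorem 1.3 and its proof]{Ru}.) Cut a finite-volume hyperbolic $3$-manifold along a separating closed incompressible surface of genus two, and reglue by the hyperelliptic involution. The result is hyperbolic, and the holonomy of each of the two pieces is unchanged up to conjugacy in $\PSL$.
\end{itemize}
Regard $Z$ as a submanifold of $S^3$. Then $U=S^3\setminus\Int Z$ is a handlebody of genus two, so the hyperelliptic involution $\iota$ of $\partial Z$ extends over $U$. By Mostow rigidity and \cite{Wa}, every self-homeomorphism of $Z$ is isotopic to the identity.

\begin{proof}[Proof of Theorem \ref{A}, with property (ii)]
\emph{Two knots.} Start with the knot $K\subset\Sigma$ of Section \ref{sec:periodic} for $p=3$. Two of the $h=2k$ trivial handles of $F$ determine an unknotted genus two boundary summand of $V_-$, contained in a ball that misses $A$. Shrink this summand into the interior of $V_-$. Its preimages $B_i=\sigma^iB_0$, $i\in\Z/3$, are unknotted handlebodies in disjoint balls, and $Y=H_-\setminus\bigcup\Int B_i$ is a compression body. Put $W=X\setminus\bigcup\Int B_i$.

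Choose a homeomorphism $U\to S^3\setminus\Int B_0$, and let $\theta\colon\partial Z\to\partial B_0$ be its restriction. Replace each $B_i$ by a copy $Z_i$ of $Z$, in two ways. For the first, use the gluing maps $\theta,\sigma\theta,\sigma^2\theta$. For the second, use
\[
\theta_0=\theta\iota,\qquad\theta_1=\sigma\theta,\qquad\theta_2=\sigma^2\theta .
\]
In both cases the ambient manifold becomes a connected sum of three copies of $U\cup Z=S^3$. So $K$ becomes a knot $K^\sharp$, respectively $K'$, in $S^3$. Denote their exteriors by $X^\sharp$ and $X'$. The action of $\sigma$ on $W$ extends to $X^\sharp$.

In both cases $\Sigma$ still bounds $H_+$ on one side. The other side is $Y\cup Z_0\cup Z_1\cup Z_2$, which is obtained from the $Z_i$ by attaching $1$-handles and so contains no incompressible torus. Since $\partial Z$ is incompressible, every meridian of this side bounds a disk in $Y$, and so belongs to $\D_-$. Thus Proposition \ref{prop:far} applies to both knots. Corollary \ref{cor:two} with trivial coefficients again shows that they are not torus knots. Hence $K^\sharp$ and $K'$ are hyperbolic of genus $g$. The surfaces $\partial Z_i$ are incompressible in both exteriors, because $S_1\cup S_2$ is incompressible and $\pi_1Z_i$ is a free factor of the fundamental group of its side.

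\emph{The degree.} Let $\rho^\sharp$ be a lift of the holonomy of $X^\sharp$. As in Section \ref{sec:periodic}, the action of $\sigma$ lifts to its flat bundle, with the same eigenvalues at all points of the axis.

The manifold $X'$ is the mutant of $X^\sharp$ along $\partial Z_0$. By Ruberman's theorem, the representations $\rho^\sharp$ and $\rho^\sharp\circ\iota_*$ of $\pi_1\partial Z_0$ are conjugate up to a homomorphism to $\{\pm1\}$. This homomorphism is trivial, because $\iota$ preserves every unoriented simple closed curve up to isotopy and no element has trace zero. So $\rho^\sharp|_{\pi_1W}$ extends to a lift of the holonomy of $X'$. In particular, the two flat bundles agree on $H_+\cap X\subset W$. Corollary \ref{cor:two} now gives $\deg\T_{K'}\le4g-2-4k$.

\emph{No symmetries.} Let $u$ be an isometry of $S^3\setminus K'$, regarded as a homeomorphism of $X'$. By Proposition \ref{prop:far}(a),(b) and \cite[Proposition 5.4]{Wa}, we may isotope $u$ to preserve $S_1\cup S_2$. It then preserves each side, since only one side has free fundamental group. The characteristic compression body is unique up to isotopy \cite{Bo}. So we may also assume that $u(W)=W$ and $u(Z_i)=Z_{s(i)}$ for a permutation $s$ of $\Z/3$. Each map $Z_i\to Z_{s(i)}$ is isotopic to the identity of $Z$. Hence $u$ preserves orientation, and
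\begin{equation}\label{eq:theta}
u\,\theta_i\simeq\theta_{s(i)}\qquad\text{for all } i .
\end{equation}

Choose $i\neq0$ with $s(i)\ne0$, and put $j=s(i)-i$. By \eqref{eq:theta}, the homeomorphism $v=\sigma^{-j}u$ of $W$ is the identity on $\partial B_i$ after an isotopy. Place the base point there. Both $\sigma$ and $u$ preserve the conjugacy class of the faithful holonomy representation $\pi_1W\to\PSL$, which is common to $X^\sharp$ and $X'$. So $v_*$ is conjugation by an element of $\PSL$. This element centralizes the nonelementary group $\pi_1\partial B_i$, so it is trivial and $v_*=\mathrm{id}$.

The Haken manifold $W$ has incompressible boundary and is not an $I$-bundle. Hence $v$ is isotopic to the identity \cite[Theorem 7.1]{Wa}. It follows that $s(0)=j$ and, by \eqref{eq:theta}, that $\theta_j\simeq\sigma^j\theta\iota$. If $j\neq0$, this says that $\iota$ is isotopic to the identity, which is false. So $j=0$, and $u$ acts trivially on $\pi_1W$. A lift of the original isometry to $\mathbb H^3$ then centralizes the nonelementary group $\pi_1W$, so the isometry is the identity.
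\end{proof}

\section{Bounded degree and unbounded Thurston norm}

\begin{proof}[Proof of Theorem \ref{C}]
\emph{The manifold.} Let $V$ be the solid torus exterior of one component of the Whitehead link. Let $O$ be the orbifold with underlying space $V$ in which the other component has cone angle $2\pi/p$. The $p$-fold cyclic cover branched over this unknotted component is the exterior of the alternating closed chain of $p$ rings. That chain is hyperbolic, with the rotation acting by isometries \cite[\S6.8]{Th}, \cite{NR}. So $O$ is hyperbolic.

Put $q=(p-1)/2$. Under the $q$-fold covering $V\to V$, the singular curve lifts to a closed chain $C=C_1\cup\dots\cup C_q\subset V$. There are disjoint meridian disks $D_1,\dots,D_q$ of $V$ such that $D_j$ meets $C$ in two points of $C_j$, of opposite signs. They cut $V$ into $q$ balls, each containing one clasp.

The group $H_1(V\setminus C;\Z)$ is free abelian on the meridians $\mu_j$ of the $C_j$ and a longitude $\ell\subset\partial V$. Let $N\to V$ be the $p$-fold cyclic cover branched over $C$ that is defined by
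\[
H_1(V\setminus C;\Z)\to\Z/p,\qquad \mu_j\mapsto j,\quad \ell\mapsto1 .
\]
Let $\sigma$ be the deck transformation corresponding to $1$. The manifold $N$ is a finite orbifold cover of $O$, so it is hyperbolic and $\sigma$ is an isometry. Its boundary is a single torus, since $\ell\mapsto1$.

\emph{Homology.} Let $\F$ be an algebraically closed field of characteristic $2$. Decomposing under $\sigma$ gives
\[
H_*(N;\F)\cong H_*(V;\F)\oplus\bigoplus_{\psi\ne1}H_*(V\setminus C;\F_\psi),
\]
where $\psi$ runs over the nontrivial characters of $\Z/p$. Here we use that $\psi(\mu_j)\ne1$, so that the tori around the $C_j$ are $\F_\psi$-acyclic. We claim that all the twisted summands vanish.

Each punctured disk $D_j\setminus C$ and each clasp complement is homotopy equivalent to a wedge of two circles on which $\psi$ is nontrivial. So its twisted homology is one-dimensional and concentrated in degree one. The group of a clasp complement is free on meridians $a,a'$ of the two strands, and the adjacent curves $\partial D_j$ represent their commutator. The Fox derivative of $[a,a']$ with respect to $a$ evaluates to $1-\psi(a')\ne0$. Hence the curves $\partial D_j$ generate all these one-dimensional homology groups.

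Consequently, the degree one Mayer--Vietoris map for $V\setminus C$ cut along the $D_j$ is identified with the one for $\partial V$ cut along the $\partial D_j$. The latter is an isomorphism, because $\psi(\ell)\neq1$. This proves the claim.

So $H_1(N;\Z/2)\cong\Z/2$, and $b_1(N)=1$. By duality, $H_1(\partial N;\Z/2)\to H_1(N;\Z/2)$ is onto. Filling a slope with nonzero image exhibits $N$ as a knot exterior in a $\Z/2$-homology sphere.

\emph{The Thurston norm.} The preimage $S_j$ of $D_j$ is a connected planar surface with $p$ boundary curves, all coherently oriented on $\partial N$. It is connected and nonseparating, so its dual class $\phi$ generates $H^1(N;\Z)$. Any surface dual to $\phi$ has a component representing a nonzero multiple of $[S_j]$, and this component has at least $p$ boundary curves. Hence the Thurston norm of $\phi$ is exactly $-\chi(S_j)=p-2$.

\emph{The degree.} The holonomy has exactly two lifts to $\SL$. They differ by $(-1)^\phi$, and their torsions are nonzero \cite[Theorem 1.1]{DFJ}. Since $\sigma$ has odd order, it preserves the conjugacy class of each. Let $E$ be the flat bundle of either lift. Lift $\sigma$ to a flat automorphism of $E$ of determinant one. Its $p$-th power is $\pm1$ by irreducibility, so after a change of sign it has order $p$.

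Let $x\in N$ lie over $C_j$. Near $x$, the isometry $\sigma^j$ is a rotation through $\pm2\pi/p$. By irreducibility, it acts on $E_x$ as one of the two lifts of this rotation to $\SL$. The lift of order $p$ has eigenvalues $\eta^{\pm1}$, where $\eta=-e^{\pi i/p}$ is a primitive $p$-th root of unity. So the eigenvalues of $\sigma$ on $E_x$ are the two $p$-th roots of unity $\zeta$ with $\zeta^j=\eta^{\pm1}$.

Now apply Proposition \ref{prop:bound} to $S_1,\dots,S_q$. Since $|P_j|=2$ and $\chi(S_j)=2-p$,
\[
e_j(\zeta)=\begin{cases}0&\text{if }\zeta^j=\eta^{\pm1},\\ 2&\text{otherwise.}\end{cases}
\]
For every $p$-th root of unity $\zeta\ne1$ there is a $j\in\{1,\dots,q\}$ with $\zeta^j=\eta^{\pm1}$. So only $\zeta=1$ contributes to the bound, and $\deg\tau\le2$.
\end{proof}

\begin{thebibliography}{DGY}

\bibitem[AD]{AD} I. Agol and N. M. Dunfield, \emph{Certifying the Thurston norm via $\mathrm{SL}(2,\C)$-twisted homology}, in: What's Next? The Mathematical Legacy of William P. Thurston, Ann. of Math. Stud. 205 (2020); arXiv:1501.02136.

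\bibitem[BP]{BP} M. Boileau and J. Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272 (2001).

\bibitem[Bo]{Bo} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[DFJ]{DFJ} N. M. Dunfield, S. Friedl and N. Jackson, \emph{Twisted Alexander polynomials of hyperbolic knots}, Exp. Math. 21 (2012), 329--352.

\bibitem[DGY]{DGY} N. M. Dunfield, S. Garoufalidis and S. Yoon, \emph{1-loop equals torsion for fibered 3-manifolds}, arXiv:2304.00469.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[FK]{FK} S. Friedl and T. Kim, \emph{The Thurston norm, fibered manifolds and twisted Alexander polynomials}, Topology 45 (2006).

\bibitem[FKK]{FKK} S. Friedl, T. Kim and T. Kitayama, \emph{Poincar\'e duality and degrees of twisted Alexander polynomials}, Indiana Univ. Math. J. 61 (2012).

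\bibitem[FV]{FV} S. Friedl and S. Vidussi, \emph{The Thurston norm and twisted Alexander polynomials}, J. Reine Angew. Math. 707 (2015).

\bibitem[He]{He} J. Hempel, \emph{3-manifolds as viewed from the curve complex}, Topology 40 (2001).

\bibitem[HLN]{HLN} J. A. Hillman, C. Livingston and S. Naik, \emph{Twisted Alexander polynomials of periodic knots}, Algebr. Geom. Topol. 6 (2006).

\bibitem[Ka]{Ka} A. Kawauchi, \emph{Almost identical imitations of $(3,1)$-dimensional manifold pairs and the branched coverings}, Osaka J. Math. 29 (1992), 299--327.

\bibitem[KL]{KL} P. Kirk and C. Livingston, \emph{Twisted Alexander invariants, Reidemeister torsion, and Casson--Gordon invariants}, Topology 38 (1999).

\bibitem[Ko]{Ko} T. Kobayashi, \emph{Heights of simple loops and pseudo-Anosov homeomorphisms}, in: Braids, Contemp. Math. 78 (1988).

\bibitem[Li]{Li} S. Y. Li, \emph{The complete $10$-tetrahedra census of orientable cusped hyperbolic $3$-manifolds}, arXiv:2512.02142.

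\bibitem[Ma]{Ma} H. Masur, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem[MY]{MY} W. H. Meeks III and S.-T. Yau, \emph{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. 56 (1981).

\bibitem[Mo]{Mo} T. Morifuji, \emph{On a conjecture of Dunfield, Friedl and Jackson}, C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem[MT]{MT} T. Morifuji and A. T. Tran, \emph{Twisted Alexander polynomials of 2-bridge knots for parabolic representations}, Pacific J. Math. 269 (2014).

\bibitem[Mu]{Mu} K. Murasugi, \emph{On periodic knots}, Comment. Math. Helv. 46 (1971).

\bibitem[Na]{Na} S. Naik, \emph{Periodicity, genera and Alexander polynomials of knots}, Pacific J. Math. 166 (1994).

\bibitem[NR]{NR} W. D. Neumann and A. W. Reid, \emph{Arithmetic of hyperbolic manifolds}, in: Topology '90, de Gruyter (1992).

\bibitem[Ru]{Ru} D. Ruberman, \emph{Mutation and volumes of knots in $S^3$}, Invent. Math. 90 (1987).

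\bibitem[Sc]{Sc} M. Scharlemann, \emph{Proximity in the curve complex: boundary reduction and bicompressible surfaces}, Pacific J. Math. 228 (2006); arXiv:math/0410278.

\bibitem[Th]{Th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes (1979).

\bibitem[Wa]{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\end{thebibliography}

\end{document}
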